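\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\lag}{\mathsf{Lag}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\perf}{\mathsf{Perf}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\del}{\partial}
\newcommand{\hT}{\widehat{T}^*}
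\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\title{Lagrangian cobordisms recover the wrapped Fukaya category of a stably polarized Weinstein manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nadler and Tanaka conjectured that their stable $\infty$-category of Lagrangian cobordisms in $M$ becomes the wrapped Fukaya category of $M$ after a change of coefficients from $\cL$, the cobordism ring spectrum of a point, to $\ZZ$. We construct such an equivalence for every stably polarized Weinstein manifold, and also in the presence of subanalytic isotropic stops. Both categories turn out to be base changes of a single category defined over the sphere spectrum. Along the way we prove that stop removal is a localization for Lagrangian cobordisms.
\end{abstract}

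\tableofcontents

\section{Introduction}

Let $M$ be a Weinstein manifold of finite type, with skeleton $\sk(M)$. Its exact Lagrangians can be organized in two ways. The wrapped Fukaya category $\cW(M)$ is defined by counting holomorphic disks. The stable $\infty$-category $\lag_\Lambda(M)$ of Nadler and Tanaka~\cite{NT} involves no analysis. Its objects are branes in $M\times T^*\RR^n$ for large $n$, and its morphisms are embedded Lagrangian cobordisms that keep away from a closed set $\Lambda\subset M$ in the negative cotangent direction.

Let $\cL$ be the endomorphism ring spectrum of the point in $\lag_{pt}(pt)$. The central conjecture of the subject, posed in~\cite{NT} and restated in~\cite[(1.1)]{T1}, is
\begin{equation}\label{eqn.conj}
D^\pi\lag_{\sk(M)}(M)\otimes_{\cL}\ZZ\simeq D^\pi\cW(M).
\end{equation}
Here $D^\pi$ is the idempotent-complete stable envelope. There is a similar conjecture for partially wrapped categories.

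Tanaka paired cobordisms with Floer theory~\cite{T1}, showed that the pairing is exact and gives a ring map $\cL\to\ZZ$~\cite{T2}, and proved that cocores and linking disks generate $\lag_\Lambda(M)$~\cite{T3}. What remained was to compute morphisms. The difficulty is that cobordisms are not visibly local. A cobordism between two small disks may travel through all of $M$, and slicing it along a hypersurface produces double points.

\subsection{Main results}

A \emph{stable polarization} of $M$ is an isomorphism of $TM\oplus\CC^k$ with the complexification of a real vector bundle. One exists on every cotangent bundle, on every smooth complete intersection in $\CC^m$ or $(\CC^*)^m$, and on every Weinstein manifold of dimension at most six with $2c_1=0$. It determines what gradings and relative Pin structures are, and we use this notion of brane on both sides of~\eqref{eqn.conj}.

\begin{theorem}\label{thm.main}
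Let $M$ be a stably polarized real analytic Weinstein manifold and $\ff\subset\del_\infty M$ a closed set, possibly empty. Assume that the union $\Lambda$ of $\sk(M)$ with the cone over $\ff$ is subanalytic and isotropic. Then there are a small stable $\infty$-category $\cA$ and equivalences
\[
D^\pi\lag_\Lambda(M)\simeq\cA\otimes\perf(\cL),
\qquad
D^\pi\cW(M,\ff)\simeq\cA\otimes\perf(\ZZ).
\]
For each cocore or linking disk $D$ there is an object $P_D\in\cA$ such that, up to shifts, the two equivalences take $D$ to $P_D\otimes\cL$ and $P_D\otimes\ZZ$.
\end{theorem}

For an associative ring spectrum $R$, the notation $\cA\otimes\perf(R)$ means the compact $R$-module objects in $\Ind\cA$. Thus the first equivalence presents cobordism theory as a category of $\cL$-modules, and $-\otimes_\cL\ZZ$ makes sense as extension of scalars along $\cL\to\ZZ$.

\begin{corollary}\label{cor.main}
There is an equivalence~\eqref{eqn.conj} for every stably polarized Weinstein manifold.
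\end{corollary}

Taking morphisms in $\cA$ gives a Floer homotopy type that computes cobordisms.

\begin{corollary}\label{cor.hom}
For cocores or linking disks $D,D'$ as in Theorem~\ref{thm.main}, there is a spectrum $\mathbb F$ such that, up to shifts,
\[
\hom_{\lag}(D,D')\simeq\mathbb F\wedge\cL
\qquad\text{and}\qquad
HW^{-*}(D,D')\cong H_*(\mathbb F;\ZZ).
\]
In particular the cobordism groups $\pi_*\hom_\lag(D,D')$ are rationally $HW^{-*}(D,D')\otimes\pi_*\cL$.
\end{corollary}

The main structural input needs neither a Weinstein structure nor a polarization. It says that removing an isotropic stop is the Verdier quotient of $\lag$ by the linking disks of that stop (Theorem~\ref{thm.removal}).

\subsection{Relation to other works, and remaining questions}

\begin{remark}[Sources of the ideas]
Stop removal, and the plan of computing a cotangent bundle by triangulating its base and then localizing, come from Ganatra, Pardon and Shende~\cite{GPS2,GPS3}. Their theorems, together with the ring map of~\cite{T2}, are our only Floer-theoretic input. Lemma~\ref{lem.germ} is a relative of the handle attachment lemma of~\cite{T3}, and Corollary~\ref{cor.gen} is a version of Tanaka's generation theorem. Building a sheaf from morphisms out of conormals of open sets is familiar in Floer theory; see~\cite{Vit}. That stabilized Weinstein manifolds are governed by topology goes back to Eliashberg and Gromov~\cite{EG}; see also~\cite{CE,EOY}. We use this fact in place of the embedding and doubling arguments of~\cite{NS,GPS3}.
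\end{remark}

\begin{remark}[The polarization]
The same hypothesis appears in the comparison of $\cW$ with microlocal sheaves in~\cite{GPS3}. Ward~\cite{Ward} has found a Weinstein manifold with $c_1=0$ that has no Fukaya category over the sphere spectrum, so a statement shaped like Theorem~\ref{thm.main} should require some tangential hypothesis. We do not treat~\eqref{eqn.conj} for manifolds that cannot be stably polarized.
\end{remark}

\begin{remark}[Naturality]
Our equivalences depend on choices. We do not prove the naturality in $M$ predicted in~\cite{T1}, and we do not compare them with the pairing constructed there. We neither use nor construct a commutative structure on $\cL$.
\end{remark}

\section{Overview of the proof}

From~\cite{NT} we use the definition of $\lag$, its stability, and the description of cones. Stability lets us test equivalences on homotopy categories. Almost all the geometry therefore concerns cobordisms and single homotopies between them. There are four steps.

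\begin{enumerate}
\item \emph{Wrapping.} A cobordism may have a negative covector away from the stop, and wrapping its target removes this negativity. Hence morphisms into $B$ do not notice a stop which $B$ never meets while wrapping. When $B$ does cross a stop, the cone is a linking disk. This gives stop removal (Section~\ref{sec.wrap}).

\item \emph{Barriers.} In a cotangent bundle there are no morphisms across a suitable stop lying over a hypersurface. This implies Mayer--Vietoris, so every object defines a sheaf of spectra.

\item \emph{The local ring.} We must show that morphisms from a small ball to the zero section of $T^*N$ form a single copy of $\cL$. We never cut the cobordism. Instead we embed $N$ in $\RR^m$ and move the entire cobordism into the stabilization directions. Together with the previous step, this computes $\lag_\Lambda(T^*N)$ (Section~\ref{sec.cot}).

\item \emph{Subcritical stabilization.} For large $k$, the manifold $M\times\CC^k$ is the completion of the cotangent bundle of a manifold with boundary. So both $\lag_\Lambda(M)$ and $\cW(M,\ff)$ are obtained from one stopped cotangent bundle by removing one stop (Section~\ref{sec.proof}).
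\end{enumerate}

\section{Geometric setup}

\subsection{Targets and branes}

As in~\cite{T1}, we put $E=F=\RR$, using $E$ for stabilization and $F$ for cobordisms. We write $p_E$ for the covector on $E^n$, $(t,p_t)$ for the direction in which a cobordism propagates, and $(u,p_u)$ for the directions of homotopies.

A \emph{target} $(X,\lambda)$ is the product of a finite type Liouville manifold with the cotangent bundle of a possibly open manifold, called the base. It carries background data for gradings and relative Pin structures; on a cotangent bundle these come from the vertical polarization. A subset is \emph{bounded} if its image in the base is relatively compact. We write $Z$ for the Liouville field and $\psi_a$ for its time $\log a$ flow, and we fix a function $\rho\ge1$ that is linear at infinity. A \emph{stop} is a closed set $\ff\subset\del_\infty X$. Its \emph{support} $\Lambda$ is the union of $\sk(X)$ and the cone over $\ff$. We use $\ff$ and $\Lambda$ interchangeably as subscripts.

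Hamiltonian flows $\phi_H^c$ satisfy $\dot q=-\del_pH$ and $\dot p=\del_qH$. With this sign, the suspension of the flow has $p_t=H$.

A \emph{brane} is a bounded, properly embedded Lagrangian with a compactly supported primitive $f$, a grading and a relative Pin structure. The last two are carried along by all our constructions, and we suppress them. A brane in $X\times T^*F^k$ is \emph{collared} if it is a product with the zero section in each direction of $F^k$ once that coordinate is large in absolute value. For collared branes, ``compact'' will mean proper over $F^k$. An \emph{isotopy} is a smooth family of branes whose primitives are supported in a fixed compact set. Its suspension is a collared brane.

\subsection{Three conical constructions}

A product of branes need not be conical at infinity and has to be corrected; see~\cite[Section~4.4]{T1} and~\cite{GPS2}. We fix explicit corrections. A \emph{gauge} on $\RR^m$ is a smooth function $a\geq1$ which equals $1$ near $0$ and is homogeneous of degree one at infinity. Gauges form a convex set. Taking $a$ \emph{flat} means replacing it by $a(\epsilon\,\cdot)$ with $\epsilon$ small.

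\paragraph{Stabilization.} For a brane $Y$ with primitive $f$, put
\begin{equation}\label{eqn.sigma}
\Sigma_aY=\{(\psi_{a(\xi)}y,\ -f(y)\nabla a(\xi),\ \xi) : y\in Y,\ \xi\in\RR^m\}\subset X\times T^*\RR^m .
\end{equation}
This is a brane with primitive $(a-\xi\cdot\nabla a)f$, and its slice at $\xi=0$ is $Y$. Substitution gives
\[
\Sigma_{a_2}\Sigma_{a_1}=\Sigma_a,\qquad a(\xi_1,\xi_2)=a_2(\xi_2)\,a_1\big(\xi_1/a_2(\xi_2)\big).
\]
We fix a gauge on $\RR$ and use $\Sigma Y$ as the conical form of $Y\times T_0^*E$.

If $\nu\to P$ is a Euclidean vector bundle with connection, then $T^*\nu=T^*P\oplus\nu\oplus\nu$. Formula~\eqref{eqn.sigma} then takes $Y\subset T^*P$ to a brane $\Sigma_\nu Y\subset T^*\nu$, for any gauge invariant under parallel transport. The composition rule is unchanged.

\paragraph{Products with curves.} Let $\gamma\subset T^*\RR$ be an embedded line whose ends are vertical rays or rays in the zero section, with a primitive $k$ vanishing on the ends. Suppose $\gamma$ is vertical for $|\tau|\geq R-1$, where $(t,\tau)$ are the coordinates. Choose $r\colon X\to[1,\infty)$ equal to $1$ on a large compact set and to $\epsilon\rho$ at infinity. In the region $|\tau|\le Rr$ put
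\begin{equation}\label{eqn.curve}
Y\otimes\gamma=\{(\phi_r^{k(t,\tau)}y,\ t,\ r(y)\tau): y\in Y,\ (t,\tau)\in\gamma\}.
\end{equation}
Beyond that region, continue each vertical end by a translate of $\Sigma_aY$. For flat $a$, both formulas give the plain product near $|\tau|=Rr$. The set~\eqref{eqn.curve} is Lagrangian because $dk\wedge dr+d(r\tau)\wedge dt=0$, and it is embedded because $\phi_r$ conserves $r$. Its primitive vanishes at infinity.

The flow in~\eqref{eqn.curve} moves $\del_\infty X$ by $O(\epsilon)$, and we always take $\epsilon$ small. If $Y$ is collared, we take $r$ translation invariant and independent of each $p_i$ near $p_i=0$. Then $Y\otimes\gamma$ is collared.

\paragraph{Homogenized flows.} Let $H\colon X\to\RR$ be linear at infinity. On $X\times T^*\RR^m$ put
\[
\tilde H(x,q,p)=a(p)\,H(\psi_{1/a(p)}x),
\]
where $a$ is a gauge independent of each $p_i$ near $p_i=0$. This function is linear at infinity, and its flow takes collared branes to collared branes. The flow conserves $p$ and acts on $X$ by $\psi_a\phi^c_H\psi_a^{-1}$. For any $C$, a flat gauge gives $\tilde H=H$ on $\{|p|\leq C\rho\}$.

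\subsection{The category $\lag_\Lambda(X)$}

Write $\lag^{NT}_\Lambda(X)$ for the $\infty$-category of~\cite{NT}, in the conventions of~\cite[Section~5]{T1}. Its $k$-simplices are collared branes in $X\times T^*E^n\times T^*F_t\times T^*F_u^{k-1}$, up to stabilization, which satisfy face conditions and on which $p_t$ is bounded below near $\Lambda\times\{p_E=0,\ p_u=0\}$. The face $u_j\ll0$ omits the vertex $j$, and the face $u_j\gg0$ is a concatenation at that vertex.

\begin{theorem}[Nadler--Tanaka~\cite{NT}]\label{thm.NT}
The $\infty$-category $\lag^{NT}_\Lambda(X)$ is stable. Its shift is the shift of brane structures, and a brane missing a neighborhood of $\Lambda\times E^n$ is zero. Up to shift, the cone of $Y\colon A\to B$ is the brane $C(Y)$ obtained by bending both ends of $Y$ down to $p_t=-\infty$ and regarding $F$ as a stabilization direction.
\end{theorem}

We form the two tails of $C(Y)$ by~\eqref{eqn.curve}, using curves in $\{p_t\leq0\}$. The fiber squares of~\cite{NT} are built by operations in the $E$ and $F$ directions. Hence the functors given by shrinking $\Lambda$, by an inclusion of targets preserving $\lambda$, or by the product with a closed zero section are exact.

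For non-empty stops we want objects to avoid the stop, as they do in Floer theory.

\begin{defn}
Take the union of the categories $\lag^{NT}_{\ff'}(X)$ over all closed neighborhoods $\ff'$ of $\ff$. Let $\lag_\Lambda(X)$ be its full subcategory of branes that meet $\Lambda\times E^n$ in a compact set. For $\ff=\emptyset$ this is $\lag_{\sk(X)}^{NT}(X)$.
\end{defn}

For a cobordism or a homotopy $Y$, put
\[
Y^-=Y\cap\{p_E=0,\ p_u=0,\ p_t\leq0\}.
\]
Since $\Lambda\supset\sk(X)$, we have $|p_t|\leq C\rho$ on $Y^-$ for some $C$. The \emph{shadow} of $Y$ is the compact set in $\del_\infty X$ of limits of $X$-components of points of $Y^-$. The shadow of an object is that of its identity. Stabilization does not change shadows. We call $Y$ \emph{admissible} if its shadow misses $\ff$. Equivalently, the part of $Y^-$ over $\Lambda$ is compact. This is an open condition.

Let $H\geq0$ be linear at infinity with bounded support, and let $\beta(t)$ be a non-decreasing step function. Let $\Phi^c$ be the flow of $\beta(t)\tilde H$. It conserves $p_E$ and $p_u$ and never decreases $p_t$, so $(\Phi^cY)^-\subset\Phi^c(Y^-)$. Given $Y$ and $c$, take the gauge flat. Then on $Y^-$ we have
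\begin{equation}\label{eqn.Phi}
\Phi^c(x,t,p_t)=\big(\phi_H^{c\beta(t)}x,\ t,\ p_t+c\beta'(t)H(x)\big).
\end{equation}

\begin{lemma}\label{lem.adm}
Morphisms in the homotopy category of $\lag_\Lambda(X)$ are admissible cobordisms, up to stabilization and admissible homotopy. The category $\lag_\Lambda(X)$ is stable, and it is equivalent to $\lag_{\Lambda\times E}(X\times T^*E)$.
\end{lemma}

\begin{proof}
Let $Y$ be a cobordism or homotopy in $\lag^{NT}_{\ff'}$, between objects of $\lag_\Lambda$. Apply $\Phi^c$ with $c$ small, $H>0$ on the shadow, and $\beta'>0$ wherever $Y$ is not a product in $t$. Then move the outgoing end back by the reverse isotopy. At infinity, a point that still has $p_t\le0$ either lies near the shadow of an end, or had $p_t<0$ before and so lay outside $\ff'$. Thus the result is admissible. Varying $c$ gives a homotopy, which is admissible if $Y$ was. This proves the first claim. The cone of an admissible cobordism is an object of $\lag_\Lambda$, and the other claims follow.
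\end{proof}

From now on cobordisms and homotopies are admissible. We will often absorb $T^*E^n$ into $X$.

\begin{remark}
One could impose the lower bound on $p_t$ for all $p_u$, and Lemma~\ref{lem.adm} would still hold. Indeed, apply to an admissible homotopy the flow of $\beta(t)|p_u|$ for a long time, cutting off $|p_u|$ in a very thin conical neighborhood of $\{p_u=0\}$. This fixes the faces, moves $X$ as little as we like, and makes $p_t$ positive wherever $p_u$ is not relatively small.
\end{remark}

\begin{lemma}\label{lem.square}
\begin{enumerate}
\item Suppose a collared brane in $X\times T^*F^2$ meets $\Lambda\times\{p_1\le0,\ p_2\le0\}$ in a compact set. Then its four sides form a homotopy commutative square.
\item An isotopy of objects $A_s$ gives an equivalence $e_A\colon A_0\to A_1$. For an isotopy of morphisms $Y_s\colon A_s\to B_s$ we have $e_B Y_0\simeq Y_1 e_A$.
\end{enumerate}
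\end{lemma}

\begin{proof}
(1) Suppose the brane is a product outside the cross $\{|t_1|<1\}\cup\{|t_2|<1\}$. Choose coordinates $(t,u)$ on $F^2$ with $u=t_2-t_1$, with $\del_1t,\del_2t\geq0$, and with $t=t_i\pm2$ far along the arms $|t_i|<1$. In these coordinates the brane is a homotopy between the two composites. It is admissible because $-dt$ lies in the negative quadrant.

(2) The suspension of $Y_s$ satisfies the hypothesis of (1). The suspension of $A_s$ followed by its reverse is isotopic, relative to the ends, to the identity.
\end{proof}

\section{Invariance}

\begin{lemma}\label{lem.push}
Let $X_0\subset X$ be an inclusion of targets preserving $\lambda$. Suppose that any finite collection of objects, morphisms and homotopies in $X$ can be moved into $X_0$ by an ambient isotopy which preserves collaring and admissibility, and which keeps inside $X_0$ those that began there. Then $\lag_{\Lambda\cap X_0}(X_0)\to\lag_\Lambda(X)$ is an equivalence.
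\end{lemma}

\begin{proof}
By Lemma~\ref{lem.square}, the functor is essentially surjective. Let $A,B$ lie in $X_0$, and let $Y\colon A\to B$ be moved to $Y'$. Then $Y\simeq e_B^{-1}Y'e_A$, and all three factors lie in $X_0$. So the functor is full on homotopy categories. Moving a homotopy shows that it is faithful. It is exact, so it is an equivalence.
\end{proof}

Let $N$ be the interior of a compact manifold with boundary. Attach an infinite collar to obtain $\hat N$, with collar coordinate $s$, dual coordinate $\sigma$, and $N=\{s<0\}$. Choose $\kappa(s)$ vanishing for $s\le0$, with $0<\kappa'\le\frac12$ for $s>0$. Put
\[
\hT N=(T^*\hat N,\ \lambda_{can}-d(\kappa\sigma)).
\]
In the $(s,\sigma)$ plane the Liouville field is $\kappa\del_s+(1-\kappa')\sigma\del_\sigma$. So $\hT N$ is a Liouville manifold with skeleton $\overline N$, and it contains $T^*N$.

\begin{prop}\label{prop.convex}
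Let $\Lambda\subset X\times\hT N$ be a support which over $\{s>-\delta\}$ is the product of a subset of $X\times T^*\del N$ with $\{\sigma=0\}$. Then
\[
\lag_{\Lambda\cap\{s<0\}}(X\times T^*N)\simeq\lag_\Lambda(X\times\hT N).
\]
In particular $\lag_\Lambda(X)\simeq\lag_{\Lambda\times\RR^k}(X\times\hT B^k)$ for any support $\Lambda\subset X$, where $B^k$ is an open ball.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem.push}. Over the collar, write the total space, including all $E$ and $F$ directions, as $X'\times T^*\RR_s$. Let $r'\geq0$ be a continuous homogeneous function on $X'$ vanishing exactly on the skeleton. Let $w(s)$ vanish for $s\le0$ and be a positive solution of $\kappa w'=w$ for $s>0$. Then $w$ and $\kappa\sigma$ are homogeneous, and $w/\kappa$ is bounded near $s=0$.

The given branes meet $\{r'=0,\ \sigma=0\}$ in a compact set. Hence they satisfy
\[
w\leq C(1+r'+|\kappa\sigma|).
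\]
The time $c$ flow of $\kappa\sigma$ conserves the right side and multiplies $w$ by $e^{-c}$. So it moves the branes into any given neighborhood of the closure of $\{s\leq0\}$ in the compactification by $\del_\infty$.

Next take $\chi\ge0$ supported in $(-\delta,\delta)$ with $\chi(0)>0$. Make $\chi(s)\sigma$ linear at infinity by extending it homogeneously from a large hypersurface compatible with the collars. This changes nothing on $\{s\leq0\}$ or on $\{\sigma=0\}$. We have $\dot s<0$ along $s=0$. So a short flow takes the closure of $\{s\le0\}$, and hence a neighborhood of it, into $\{s<0\}$.

Both Hamiltonians are translation invariant in the $E$ and $F$ directions and vanish on $\{\sigma=0\}$. On that hypersurface their flows move only $s$. Thus they preserve admissibility.
\end{proof}

\begin{prop}\label{prop.liouville}
A diffeomorphism $\varphi\colon X\to X'$ of Liouville manifolds with $\varphi^*\lambda'=\lambda+dh$, where $h$ has compact support, induces an equivalence $\lag_\ff(X)\simeq\lag_{\varphi\ff}(X')$. Here $\varphi$ is assumed to respect the background data up to homotopy.
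\end{prop}

\begin{proof}
We may assume that $\varphi$ is the identity. Give $X\times T^*\RR_s$ the form $\lambda+\sigma\,ds+d(\beta(s)h)$ and the stop $\ff\times\RR$, where $\beta$ steps from $0$ to $1$ on $[0,1]$. The Liouville field is $Z_s+(\sigma+\beta'h)\del_\sigma$, with $Z_s$ tangent to $X$. It preserves $s$, so our definitions apply with base $\RR_s$. The parts over $s<0$ and $s>1$ are the stabilizations of the two given manifolds. We claim that both inclusions are equivalences.

Let $K\subset X$ be a Liouville domain containing the support of $h$. Choose a large hypersurface transverse to the Liouville field and equal to $\{\sigma=\pm R\}$ over $K$. Let $G=\sigma$ inside it, extend $G$ homogeneously outside, and smooth the corner. Outside the hypersurface, $\del_\sigma G$ is invariant under the Liouville flow, being a Poisson bracket with $s$. Its values there are $1$ or $R/(R\pm\beta'h)$. So $\del_\sigma G\geq\frac12$ everywhere for large $R$, and $G=\sigma$ near the stop.

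The homogenized flows of $\pm G$ therefore preserve admissibility and move $s$ with speed at least $\frac12$. Now apply Lemma~\ref{lem.push}.
\end{proof}

By Moser's argument, Proposition~\ref{prop.liouville} covers Liouville homotopies. It also covers ambient contact isotopies of the stop.

\section{Wrapping and stop removal}\label{sec.wrap}

\subsection{Wrapping}

Let $K\subset\del_\infty X\setminus\ff$ be compact. A \emph{wrapping} of $K$ is a positive contact Hamiltonian $H$, defined on an open set between $K$ and $\del_\infty X\setminus\ff$, whose trajectories from $K$ exist for all positive time.

\begin{lemma}\label{lem.wrap}
Let $\ff\subset\fg$ be stops and let $A,B\in\lag_\fg(X)$. Let $Y$ be a morphism or a homotopy from $A$ to $B$ in $\lag_\ff(X)$, and let $H$ be a wrapping of its shadow. Let $c$ be large, and suppose that $\phi^c_H$ moves the shadow of $B$ off $\fg$. Then the flow gives a morphism $w\colon B\to B^c$ in $\lag_\fg(X)$ with the following properties.
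\begin{enumerate}
\item If $Y$ is a morphism, then $wY$ is homotopic in $\lag_\ff$ to a morphism of $\lag_\fg$.
\item If $Y$ is a homotopy between morphisms $Y_0,Y_1$ of $\lag_\fg$, then $wY_0\simeq wY_1$ in $\lag_\fg$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $Y$ is a product for $t\notin[0,1]$. There is a constant $C$ with $|p_t|<CH$ on $Y^-$ near infinity. In case (2), choose $\delta>0$ so that the flow keeps the shadows of $Y_0$ and $Y_1$ off $\fg$ up to time $\delta$. In case (1) put $\delta=1$. Let $\beta$ step from $0$ to $1$ on $[-2,3]$, with $\beta'>0$ in the interior and $\beta'\geq(C/\delta)\beta$ on $[0,1]$. Let $\beta_1$ step in the same way on $[2,3]$, and put $\beta_s=(1-s)\beta+s\beta_1$.

We require $c\beta'\geq C$ on $[0,1]$. Cut off $H$ outside the region swept by the shadow up to time $c$, and extend it to a non-negative function on $X$. Let $\Phi_s$ be the time $c$ flow of $\beta_s\tilde H$, and put $w=\Phi_1(B\times F)$. Then $\Phi_sY$ is an isotopy in $\lag_\ff$, relative to the ends, from $\Phi_0Y$ to $wY$.

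By~\eqref{eqn.Phi}, the shadows of $w$ and of $\Phi_0Y$ consist only of the shadows of their ends. So both are admissible for $\fg$. This proves (1).

For (2) it remains to see that every $\Phi_sY_i$ is admissible for $\fg$. Consider a point of $Y_i^-$ near infinity with $t\in[0,1]$. If $c\beta_s(t)\le\delta$, it stays off $\fg$. Otherwise $c\beta'_s(t)\geq C$, so its covector becomes positive. Points with $t\notin[0,1]$ contribute only the shadows of $A$, $B$ and $B^c$.
\end{proof}

\begin{corollary}\label{cor.trap}
Let $\ff\subset\fg$ and $B\in\lag_\fg(X)$. Suppose that every compact subset of $\del_\infty X\setminus\ff$ containing the shadow of $B$ has a wrapping under which that shadow never meets $\fg$. Then $\hom_\fg(A,B)\simeq\hom_\ff(A,B)$ for all $A\in\lag_\fg(X)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem.square}, the morphism $w$ is an equivalence in $\lag_\fg$. Apply Lemma~\ref{lem.wrap} to all shifts of $A$.
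\end{proof}

\subsection{Linking objects}

A point of $\Lambda$ is \emph{smooth} if $\Lambda$ is a Lagrangian submanifold near it. An object \emph{links} $\Lambda$ at a smooth point $x$ if it meets $\Lambda\times E^n$ exactly once, transversally, at a point over $x$.

\begin{lemma}\label{lem.cone}
Let $Y\subset X\times T^*F$ be a morphism and let $c>0$. If $Y$ misses $\Lambda\times\{p_t=c\}$, then $Y$ is an equivalence. If it meets this set exactly once, transversally, over a smooth point $x$, then its cone is equivalent to an object linking $\Lambda$ at $x$.
\end{lemma}

\begin{proof}
Choose a compactly supported function $b(t)$ with $b'=c$ over $C(Y)$, and a cutoff function $\eta$ equal to $1$ on $[0,1]$. Consider the Hamiltonian $b(t)\eta(\rho/R)$, cut off for large $|p_t|$ and far away in the base. Over the relevant range of $t$, its time one map takes $\Lambda\times E$ to a set which equals $\Lambda\times\{p_t=c\}$ where $\rho\leq R$. Elsewhere this set has $0\le p_t\le c$ and lies within $O(1/R)$ of the stop, with distance measured in $\del_\infty X$. For large $R$ this second part misses the object $C(Y)$. Apply the inverse isotopy to $C(Y)$ and use Theorem~\ref{thm.NT}.
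\end{proof}

\begin{lemma}\label{lem.germ}
Two objects linking $\Lambda$ in the same component of its smooth locus are equivalent up to shift.
\end{lemma}

\begin{proof}
By a compactly supported isotopy preserving $\Lambda$, we may assume both link at one point $x$. By Proposition~\ref{prop.convex} we may assume $x\notin\sk(X)$. Absorb $T^*E^n$ into $X$. We construct a disk $D$ to which any such object $A$ is equivalent.

\emph{The disk.} The Legendrian neighborhood theorem gives Darboux coordinates on a $Z$-invariant neighborhood of $x$ in which
\[
x=0,\qquad\Lambda=\{p=0\},\qquad Z=\del_{q_1}+p\,\del_p .
\]
After rescaling $q_2,q_3,\ldots$, the chart contains a box $\{|q|\leq5,\ |p|\leq\delta\}$. Put $h=\chi(q)\eta(p)p_1$, supported in this box, where $\chi$ and $\eta$ are cutoff functions equal to $1$ near $0$ and $|\nabla\chi|\leq\frac12$.

Let $Z'$ and $\psi'_a$ be the Liouville field and flow of $\lambda'=\lambda+dh$. Then $Z'$ is tangent to $\Lambda$ and equals $p\,\del_p$ near $x$. In the chart it satisfies $\dot p=p+\eta p_1\nabla\chi$, so $|p|$ grows exponentially. Hence every trajectory outside $\Lambda$ eventually follows $Z$ to a point of $\del_\infty X\setminus\ff$. Let $\Delta$ be a small open disk about $x$ in $\{q=0\}$, and put $D=\bigcup_a\psi'_a\Delta$. This brane links $\Lambda$ at $x$.

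\emph{The cobordism.} After a local isotopy, $A$ contains $\Delta$. We can also arrange $f(x)=0$, using a Hamiltonian that is constant on a large compact set and is cut off slowly. Then the $\lambda'$-primitive of $A$ vanishes on $\Delta$.

Let $\gamma$ be a curve that starts along the negative zero section and ends going up over $t=0$. Form $A\otimes\gamma$ with respect to $\lambda'$, with one change: we take $r$ equal to $1$ near $\Lambda$. Precisely, $r$ is a function of a Hamiltonian $H\ge0$ which is linear at infinity, vanishes on $\Lambda$, and is proper on the forward $Z'$-orbit of $A\cup D$. We take $r=1$ for $H$ below a large constant and $r=\epsilon H$ for large $H$.

For $y\in(A\cup D)\setminus\Delta$ we have $r(\psi'_ay)\geq c_0a$, with $c_0>0$ fixed. So if $S$ is large, formula~\eqref{eqn.sigma} shows that in the region $\{p_t\geq Sr\}$ the brane $A\otimes\gamma$ is just $D\times\{t=0\}$. Replace this part by $D\otimes\gamma'$. Here $\gamma'$ starts upward at $(0,S)$, moves to the right of all of $A\otimes\gamma$, and descends to the positive zero section, with a lobe making its primitive vanish at the end.

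The result is an embedded cobordism from $A$ to $D$. On it $|p_t|/r$ is bounded, so it is also a brane for $\lambda$. It retracts onto $A$, so the brane structure extends. The flows $\psi'$ and $\phi_r$ preserve $\Lambda$ and fix $x$, so the cobordism meets $\Lambda\times T^*F$ only in a curve over $x$ on which $p_t$ is bounded. By Lemma~\ref{lem.cone} it is an equivalence. Finally, any two brane structures on the disk $D$ differ by a shift.
\end{proof}

We write $D_x$ for the resulting object, defined up to shift. Off the skeleton it is the usual linking disk. On the skeleton it exists by Proposition~\ref{prop.convex}. By Lemma~\ref{lem.germ}, the equivalences of Propositions~\ref{prop.convex} and~\ref{prop.liouville} match the objects $D_x$ at corresponding smooth points.

\subsection{Stop removal}

Call a stop \emph{tame} if it is a locally finite union of isotropic submanifolds, and is Legendrian away from a closed union of those of lower dimension. Subanalytic isotropic stops are tame.

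\begin{theorem}\label{thm.removal}
Let $\ff\subset\fg$ be stops with $\fg$ tame. Then $\lag_\ff(X)$ is the Verdier quotient of $\lag_\fg(X)$ by the objects $D_x$ at smooth points of $\fg\setminus\ff$.
\end{theorem}

\begin{proof}
These objects vanish in $\lag_\ff$, so there is a functor from the quotient. It is essentially surjective because a generic Legendrian misses $\fg$.

Now apply Lemma~\ref{lem.wrap}, after absorbing all stabilization directions into $X$. Wrappings exist: take a non-negative Hamiltonian with compact support in $\del_\infty X\setminus\ff$. By Sard's theorem, $\phi_H^c(\del_\infty B)$ misses the isotropic set $\fg$ for almost every $c$. The morphism $w$ is the suspension of an isotopy whose Hamiltonian is positive at infinity.

Perturb this isotopy, relative to its endpoints, so that it crosses $\fg$ finitely many times, transversally and at smooth points, one point at a time. Then $w$ is a composite of suspensions with one crossing each. For large $c'$, each of these meets the support of $\fg$ times $\{p_t=c'\}$ in one transverse point. By Lemmas~\ref{lem.cone} and~\ref{lem.germ}, $w$ is invertible in the quotient. Parts (1) and (2) of Lemma~\ref{lem.wrap} now give fullness and faithfulness.
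\end{proof}

Put $\hat X=X\times\hT B^1$, with coordinates $(z,\tau)$ on the second factor. Its skeleton is $\sk(X)\times[-1,1]$.

\begin{lemma}\label{lem.off}
For any object $A$, the brane $\Sigma A\subset\hat X\times T^*E^n$ can be moved off the skeleton by a compactly supported isotopy which preserves $\{\tau=0\}$ and changes only $z$ on it.
\end{lemma}

\begin{proof}
The intersection with the skeleton is compact and lies in $\{z=\tau=0\}$. Move it to $z=2$ by a Hamiltonian $\chi\cdot\tau$, with $\chi$ compactly supported.
\end{proof}

\begin{corollary}[compare~\cite{T3}]\label{cor.gen}
If $\Lambda$ is subanalytic and isotropic, the objects $D_x$ split-generate $\lag_\Lambda(X)$.
\end{corollary}

\begin{proof}
The stop of $\Lambda\times\RR\subset\hat X$ is tame. By Lemma~\ref{lem.off}, removing it kills every object. Apply Theorem~\ref{thm.removal}.
\end{proof}

\section{Cotangent bundles}\label{sec.cot}

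Fix a closed analytic manifold $Q$. Let $N$ be either $Q$ or the interior of a compact domain in $Q$ with analytic boundary. Subanalytic will mean subanalytic in $T^*Q$. For a ring spectrum $R$, let $\Sh_\Lambda(N;R)$ be the category of sheaves of $R$-modules whose microsupport lies in $-\Lambda$.

\begin{theorem}\label{thm.cot}
Let $\Lambda\subset T^*N$ be a subanalytic isotropic support. Then
\[
\Ind\lag_\Lambda(T^*N)\simeq\Sh_\Lambda(N;\cL),
\]
and $D_x$ corepresents the microstalk at $-x$, up to shift. On the zero section, microstalk means stalk.
\end{theorem}

The proof occupies this section.

\subsection{Barriers}

An object $A\subset T^*N\times T^*E^n$ is \emph{carried by} $U\subset N$ if $A\cap\{p_E=0\}$ lies over $U$.

\begin{lemma}\label{lem.carry}
Suppose a morphism $Y\subset T^*N\times T^*F$ has $p_t=0$ away from a compact set $K\subset N$. Then its cone is equivalent to an object carried by any given neighborhood of $K$.
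\end{lemma}

\begin{proof}
Apply a short flow of $-t\tilde\rho$ to $C(Y)$. This strictly decreases $p_t$. A point that ends with $p_t=0$ began with $p_t>0$, hence over $K$.
\end{proof}

\begin{prop}\label{prop.barrier}
Let $N=N_-\sqcup(P\times[-1,1])\sqcup N_+$, where $P$ is a closed hypersurface and $N_\pm$ are open. Let $\Lambda$ be any support which over the collar has the form $\Lambda_P\times T^*[-1,1]$. If $A$ is carried by $N_+$ and $B$ by $N_-$, then $\hom_\Lambda(A,B)=0$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop.convex} we may work in $\hat X=T^*N\times\hT B^1$ with support $\hat\Lambda=\Lambda\times\RR$. Let $\Lambda_0$ be the union of $\sk(\hat X)$ with the part of $\hat\Lambda$ over $N\setminus N_+$. By Lemma~\ref{lem.off}, $A$ is zero in $\lag_{\Lambda_0}(\hat X)$. So it suffices to check the hypothesis of Corollary~\ref{cor.trap} for $B$ and $\Lambda_0\subset\hat\Lambda$. Let $K$ be a compact set at infinity missing $\Lambda_0$.

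Over the collar, write $\hat X=X'\times T^*[-1,1]$ with coordinates $(s,\sigma)$, and $\hat\Lambda=\Lambda'\times T^*[-1,1]$. Choose a homogeneous function $H'\geq0$ on $X'$ which is smooth off $\sk(X')$ and vanishes exactly on $\Lambda'$. Choose $\chi(s)\ge0$ supported in $(-1,1)$ and positive on $[-\frac12,\frac12]$. Choose a contact Hamiltonian $H''\geq0$ with compact support off $\Lambda_0$, which vanishes for $|s|\leq\frac12$ and is positive on the rest of $K$. Then
\[
H=\chi(s)H'+H''
\]
is continuous, zero on $\Lambda_0$, smooth off $\Lambda_0$, and positive on $K$.

Let $\hat\rho$ be a positive homogeneous function on $\hat X\setminus\sk(\hat X)$ that equals $|\sigma|$ near $\sk(X')\times T^*[-1,1]$. Then $|\{H,\hat\rho\}|\leq C\hat\rho$. Since $H$ is conserved, $H/\hat\rho$ decays at most exponentially along trajectories. Hence they never reach $\Lambda_0$, and $H$ is a wrapping of $K$.

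For $|s|<\frac12$ we have $\dot s=-\del_\sigma H=0$. So the shadow of $B$ never crosses $s=0$. It therefore stays in the region where $\hat\Lambda=\Lambda_0$, and never meets $\hat\Lambda$.
\end{proof}

\subsection{Branes from open sets}

Fix a curve $\gamma\subset\{\tau\geq0\}$ whose ends are the upward ray over $0$ and the ray $[1,\infty)$ of the zero section. We ask that $\tau=0$ only along the horizontal end, and that the rest of $\gamma$ lie over $(-1,1)$. A small overshoot to the left of $0$ makes the primitive vanish on both ends.

Let $\cG$ be the poset of smooth functions $g\colon N\to[-2,2]$ that have no critical values in $[-1,1]$ and for which the closure of $\{g>-2\}$ is compact. We call this closure the support of $g$. Put
\[
L_g=\{(q,\ \tau\,dg(q)) : (g(q),\tau)\in\gamma\}.
\]
This is a smoothing of the domain $\{g>0\}$ together with its inward conormal. It is an object of $\lag_\Lambda$ when $dg\notin\Lambda$ along $\{g=0\}$. Let $\cG_\Lambda$ be the poset of such $g$.

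\begin{lemma}\label{lem.functor}
The assignment $g\mapsto L_g$ extends to a functor $\cG_\Lambda\to\lag_\Lambda(T^*N)$, compatibly with changes of $\Lambda$ and with the inclusion $N\subset Q$.
\end{lemma}

\begin{proof}
To a chain $g_0\leq\dots\leq g_k$ assign the brane $L_g$ over $N\times F^k$, where
\[
g(q,t,u)=g_0+\sum_j\beta(\theta_j(t,u))\,(g_j-g_{j-1}).
\]
Here $\beta$ steps from $0$ to $1$ on $[0,1]$ with $\beta'>0$ in the interior, $\del_t\theta_j>0$, and $\theta_1\geq\dots\geq\theta_k$. These conditions on the $\theta_j$ are convex, so the $\theta_j$ can be chosen inductively to satisfy the face conditions. The model is $\theta_j=t-t_j$ with $t_1=0$ and $t_{j+1}=t_j+\beta(u_j)(j-t_j)$.

We have $\del_tg\geq0$. Where $\del_tg=0$, each $j$ has either $\beta(\theta_j)\in\{0,1\}$ or $g_j=g_{j-1}$ to first order at $q$. So $g$ agrees there with some $g_i$ to first order in $q$. It follows that $g$ has no critical values in $[-1,1]$, and that $L_g$ has $p_t\geq0$ and is admissible. The assignment respects faces and identity edges, so it defines a functor by~\cite{T4}.
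\end{proof}

Write $L_{\varphi>c}$ for $L_{\chi\circ\varphi}$, where $\chi$ is a steep increasing step function from $-2$ to $2$ that vanishes at $c$. We assume the superlevel sets involved are compact.

\begin{lemma}\label{lem.morse}
\begin{enumerate}
\item If $\varphi_s$ is an increasing family with $d\varphi_s\notin\Lambda$ along $\{\varphi_s=0\}$, then $L_{\varphi_0>0}\to L_{\varphi_1>0}$ is an equivalence.
\item Suppose that over $\{a\le\varphi\leq b\}$ the graph of $d\varphi$ meets $\Lambda$ once, transversally, at a smooth point $x$ over the interior. Then the cone of $L_{\varphi>b}\to L_{\varphi>a}$ is a shift of $D_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case there is an evident increasing path $g_t$ between the two functions, obtained by varying $s$ or the level. Interpolate linearly between this path and a slower version of the path in Lemma~\ref{lem.functor}. The first order argument given there shows that this is an isotopy of morphisms. For large $c$, the cobordism given by $g_t$ meets $\Lambda\times\{p_t=c\}$ nowhere in case (1), and in one transverse point on the ray of $x$ in case (2). Apply Lemma~\ref{lem.cone}.
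\end{proof}

Call an open set $V\subset N$ \emph{adapted} to $\ff$ if it carries a smooth function $\varphi>0$ with compact superlevel sets such that:
\begin{itemize}
\item $d\varphi\notin\Lambda$ wherever $\varphi\leq1$, and
\item the Legendrians $\del_\infty L_{\varphi>\delta}$ leave every compact subset of $S^*N\setminus\ff$ as $\delta\to0$.
\end{itemize}
The objects $L_{\varphi>\delta}$ with $\delta\leq1$ are then all equivalent, and we call them $L_V$. For a small round ball $B$, we also write $L_B$ for the brane of a defining function.

\begin{lemma}\label{lem.stalk}
Let $V$ be adapted to $\ff$. In (2) and (3), assume $\ff$ is subanalytic and isotropic.
\begin{enumerate}
\item If $\fg\supset\ff$ misses $\del_\infty L_{\varphi>\delta}$ for all $\delta\leq1$, then $\hom_\fg(A,L_V)\simeq\hom_\ff(A,L_V)$ for all $A\in\lag_\fg$.
\item If $q\notin V$, then $\colim_{B}\hom_\ff(L_B,L_V)=0$, where $B$ runs over small balls about $q$.
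\item If $q\in V\subset V'$ and $V'$ is also adapted, then $\hom_\ff(L_B,L_V)\simeq\hom_\ff(L_B,L_{V'})$ for all small balls $B$ about $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a compact set $K\subset S^*N\setminus\ff$, choose $\delta$ so that $\del_\infty L_{\varphi>\delta}$ misses $K$. Use $s=\varphi$ as a collar coordinate, with covectors $(p,\sigma)$. Near $\{p=0,\ \sigma>0,\ \delta\leq s\leq1\}$ put
\[
H=\sigma(s-\delta)^2+|p|^2/\sigma .
\]
Extend $H$ to a non-negative Hamiltonian with compact support in $S^*N\setminus\ff$, positive on $K$. Its flow moves $\del_\infty L_{\varphi>1}$ through the conormals of the levels in $(\delta,1]$. Apply Corollary~\ref{cor.trap}.

(2) Let $y$ be a morphism from a shift of $L_B$ to $L_{\varphi>1}$. Choose $\delta$ so that $\del_\infty L_{\varphi>\delta}$ misses the shadow of $y$, and add this Legendrian to $\ff$ to get $\ff_1$. Then $y$ is a morphism for $\ff_1$, and $\{\varphi>\delta\}$ is adapted to $\ff_1$. Choose a smaller ball $B'$, surrounded by a spherical shell, both missing $\{\varphi\geq\delta\}$. Add the whole cosphere bundle of the shell to $\ff_1$ to get $\fg$. By (1) and Proposition~\ref{prop.barrier},
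\[
\hom_{\ff_1}(L_{B'},L_{\varphi>1})\simeq\hom_\fg(L_{B'},L_{\varphi>1})=0.
\]
So $y$ vanishes on $B'$.

(3) Represent $L_V\to L_{V'}$ by functions $g\le g'$ that equal $2$ near $q$. Add to $\ff$ the cosphere bundle of a small shell around $B$. By (1), neither side changes. By Lemma~\ref{lem.carry}, the cone of $L_g\to L_{g'}$ is carried by the outside of the shell. Apply Proposition~\ref{prop.barrier}.
\end{proof}

\subsection{The local ring}

In this subsection the stop is empty unless it is mentioned. The set $N$ is adapted to the empty stop, and $L_Q$ is the zero section of $T^*Q$. Fix a chart $B_0\cong\RR^d$ in $N$ centered at $q_0$, and a round ball $B\subset B_0$ about $q_0$. Let $\iota\colon L_B\to L_N$ be the morphism of Lemma~\ref{lem.functor}. The exact functor $Q\times-$ gives a ring map $\cL\to\End(L_Q)$.

\begin{prop}\label{prop.local}
Composition with $\iota$ is an equivalence
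\[
\End_{T^*B_0}(L_B)\longrightarrow\hom_{T^*N}(L_B,L_N).
\]
For $N=Q$, the right side is a free $\cL$-module of rank one on $\iota$.
\end{prop}

Fix an isotopy in $T^*B_0$ from $L_B$ to the fiber $T=T^*_{q_0}N$, and use it to identify the two. Embed $N$ in $\RR^m$ with normal bundle $\nu$, flat over $B_0$, and identify $\nu$ with a tubular neighborhood. Then $Y\mapsto\Sigma_\nu Y$ defines a multiplicative map
\[
\Pi\colon\pi_*\End_{T^*N}(T)\longrightarrow\pi_*\End_{T^*\RR^m}(T^*_{q_0}\RR^m)=\pi_*\cL .
\]
It is compatible with stabilization, because a change of gauge is an isotopy that fixes cotangent fibers.

\begin{lemma}\label{lem.transplant}
If $\Pi y_1=\Pi y_2$, then $\iota y_1=\iota y_2$.
\end{lemma}

We first generalize the construction $L_g$. Let $Y$ be a collared brane in $T^*P\times T^*F^k$. Let $g\colon P\times N\to[-2,2]$ be a smooth family of elements of $\cG$ with supports in a fixed compact set. Pull back $Y\otimes\gamma$ along $(e,q)\mapsto(e,g(e,q))$:
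\[
Y_g=\{(e,q;\ p+\tau\,dg) : (e,p;\ g(e,q),\tau)\in Y\otimes\gamma\}\subset T^*(P\times N)\times T^*F^k.
\]
This is a brane, because the map is a submersion wherever $Y\otimes\gamma$ is neither empty nor a product with the zero section. A point of $Y_g$ with zero covector in $N$ has $\tau=0$. So $Y_g$ is admissible when $Y$ is. We need two further facts.

\emph{(a) Naturality.} Let $Y\colon A\to A'$ be a morphism and $g_0\leq g_1$. Apply the construction to $g=g_0+\beta(t')(g_1-g_0)$, with $N\times F_{t'}$ in place of $N$. This gives a brane over $F_t\times F_{t'}$. At a point with zero covector in $P\times N$ and $\tau>0$, we have $d_Ng=0$. As in Lemma~\ref{lem.functor}, this forces $\del_{t'}g>0$, so $p_{t'}>0$. Points with $\tau=0$ are points of $Y$. Hence Lemma~\ref{lem.square} gives
\begin{equation}\label{eqn.nat}
A'_g\circ Y_{g_0}\simeq Y_{g_1}\circ A_g .
\end{equation}

\emph{(b) Disk bundles.} Suppose $\{g_0>0\}$ is a tubular neighborhood of the graph of a map $\ell\colon P\to N$, and $g_0$ is a function of the radius, linear where $|g_0|\le1$. Then $Y_{g_0}$ is isotopic to $\Sigma_{\ell^*TN}Y$. Indeed, $Y_{g_0}$ has the form
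\[
\{(y,\ tv,\ \tau v) : (y,t,\tau)\in Y\otimes\gamma_0,\ |v|=1\},
\]
where $\gamma_0$ is a centrally symmetric curve made of two copies of $\gamma$. Rotate $\gamma_0$ to the vertical line through centrally symmetric curves. Symmetry keeps the primitive equal on the two ends. Admissibility is tested at $\tau=0$, where $Y$ is moved only by $O(\epsilon)$, so it persists.

\begin{proof}[Proof of Lemma~\ref{lem.transplant}]
Choose $n$ and representatives $Y_1,Y_2$ over $N\times E^n$ such that the cobordisms $Y_i'=\Sigma_\nu Y_i$ are joined by a homotopy $W$ over $\RR^m\times E^n$. Their ends are shifts of the fiber $T'$ at $(q_0,0)$. Let $P\subset\nu\times E^n$ be a relatively compact open set over which both $Y_i'$ lie. Let $\ell\colon P\to N$ be a small perturbation of the projection that is constant near $(q_0,0)$.

Choose $g_0$ as in (b). Choose $g_1\geq g_0$ depending only on the $N$ variable, with $L_{g_1}=L_N$. We take the function $r$ in~\eqref{eqn.curve} to be a gauge in the covector variables. We now regard $\RR^m\times E^n$ as stabilization directions, so that everything takes place in $\lag_N(T^*N)$. By~\eqref{eqn.nat},
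\[
T'_g\circ(Y'_i)_{g_0}\simeq(Y'_i)_{g_1}\circ T'_g .
\]
The function $g_1$ is defined over all of $\RR^m\times E^n$, so $W_{g_1}$ makes sense. It shows that the right side is independent of $i$.

We identify the two factors on the left. Near $(q_0,0)$ the function $g$ does not depend on the $P$ variable. Comparing~\eqref{eqn.sigma} with~\eqref{eqn.curve}, we see that $T'_g$ is $\Sigma_r$ of the morphism $L_{g_0(q_0,0,\cdot)}\to L_{g_1}$. Thus it is $\iota$, up to an equivalence of its source.

Next, deform $\ell$ to the projection and use (b). This makes $(Y_i')_{g_0}$ isotopic to $\Sigma_{\nu\oplus TN}Y_i$, placed in a tubular neighborhood of the diagonal copy of $N$ in $\RR^m\times N$. Scaling $\RR^m$ moves this copy to $0\times N$. By uniqueness of tubular neighborhoods, followed by a deformation of the gauge and the connection, $(Y'_i)_{g_0}$ is isotopic to $\Sigma^mY_i$. On the ends, this isotopy does not depend on $i$.

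By Lemma~\ref{lem.square} we conclude that $\iota ey_1=\iota ey_2$. Here $e$ is the automorphism of $T$ produced by the isotopy of the ends, and it does not depend on the $y_i$. Since $\Pi$ is multiplicative, we may apply this conclusion to $e^{-1}y_1$ and $e^{-1}y_2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.local}]
Over $B_0$, the operation $\Sigma_\nu$ is a stabilization, followed by a permutation of coordinates and by an embedding $\RR^m\to\RR^m$ fixing $q_0$. We may take both of these to preserve orientation. They are then isotopic to the identity through embeddings that fix $q_0$. So $\Pi$ restricts to a bijection on $\pi_*\End_{T^*B_0}(L_B)$.

Let $\ff$ be the inward conormal of a slightly larger ball $B'$. Then $B'$ and $N$ are adapted to $\ff$, and $L_B=L_{B'}$ is equivalent to the brane of any smaller concentric ball. By parts (3) and (1) of Lemma~\ref{lem.stalk}, composition with $\iota$ gives
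\begin{equation}\label{eqn.excise}
\End_\ff(L_B)\simeq\hom_\ff(L_B,L_N)\simeq\hom_\emptyset(L_B,L_N).
\end{equation}
So every class on the right is $\iota y$ for some endomorphism $y$. Choose $y_0$ over $B_0$ with $\Pi y_0=\Pi y$. Then $\iota y_0=\iota y$ by Lemma~\ref{lem.transplant}. This proves surjectivity.

For injectivity, Lemma~\ref{lem.push} lets us represent endomorphisms over $B_0$ by cobordisms over $B'$, which are admissible for $\ff$. If $\iota y_0=\iota y_0'$, then $y_0=y_0'$ in $T^*N$ by~\eqref{eqn.excise}. Hence $\Pi y_0=\Pi y_0'$, and so $y_0=y_0'$ over $B_0$.

Finally let $N=Q$, and let $Y$ represent a class in $\pi_*\cL$. Take $P=E^n$, let $g_0$ define $B$, and let $g_1=2$. Then~\eqref{eqn.nat} reads $(Q\times Y)\circ\iota\simeq\iota\circ Y_{g_0}$. By (b), $Y\mapsto Y_{g_0}$ is the stabilization isomorphism from $\pi_*\cL$ to $\pi_*\End_{T^*B_0}(L_B)$. This proves the second claim.
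\end{proof}

\subsection{Sheaves}

We recall some facts from~\cite{KS} and~\cite[Sections 2 and 4]{GPS3}; for coefficients in spectra, see~\cite{RS,JT,NS}. A subanalytic isotropic support $\Lambda$ lies in the union $T^*_\cS N$ of the conormals to the strata of some subanalytic Whitney triangulation $\cS$. We triangulate $Q$ so that $N$ is a union of strata.
\begin{itemize}
\item The sheaves microsupported in $T^*_\cS N$ are the $\cS$-constructible ones. They are the same as presheaves on the poset $\cP$ of open stars. Sections over the star of a stratum agree with sections over a small ball centered on that stratum.
\item Such a sheaf lies in $\Sh_\Lambda$ if and only if its microstalk at $-x$ vanishes for each smooth point $x$ of $T^*_\cS N\setminus\Lambda$.
\item For $\varphi$ as in Lemma~\ref{lem.morse}(2), the fiber of restriction from $\{\varphi>a\}$ to $\{\varphi>b\}$ is the microstalk at $-x$, up to shift. Such a $\varphi$ exists for every smooth point $x$.
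\end{itemize}

Write $\cC_\Lambda=\Ind\lag_\Lambda(T^*N)$. For $U\subset N$ open and $G\in\cC_\Lambda$, put
\[
\Theta(U)=\colim_g L_g,\qquad\cF_G(U)=\hom(\Theta(U),G),
\]
where $g$ runs over the elements of $\cG_\Lambda$ supported in $U$. By Sard's theorem this poset is filtered, and it is cofinal among all elements of $\cG$ supported in $U$. So $\Theta$ commutes with stop removal, and $G\mapsto\cF_G$ commutes with the right adjoint of stop removal. If $V$ is adapted, then $\Theta(V)=L_V$. By Lemma~\ref{lem.morse}(1), we also have $\Theta(\{\varphi>c\})\simeq L_{\varphi>c}$ whenever the latter is an object.

\begin{prop}\label{prop.sheaf}
The presheaf $\cF_G$ is a sheaf of spectra with microsupport in $-\Lambda$. Its microstalk at $-x$ is $\hom(D_x,G)$ up to shift. If $\cF_G=0$, then $G=0$.
\end{prop}

\begin{proof}
Clearly $\Theta(\emptyset)=0$, and $\Theta$ preserves filtered unions. By~\cite[Theorem~7.3.5.2]{HTT}, the sheaf property reduces to Mayer--Vietoris for two open sets $U_1,U_2$.

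Choose $\varphi$ so that $\{\varphi\geq0\}$ is a large compact subset of $U_1\cup U_2$. The two compact sets $\{\varphi\geq0\}\setminus U_i$ are disjoint. Choose $\alpha_1,\alpha_2\geq0$ supported in disjoint small neighborhoods of them, and large on them. For small generic $c>0$, the superlevel sets at $c$ of
\[
\varphi-\alpha_1-\alpha_2,\qquad\varphi-\alpha_1,\qquad\varphi-\alpha_2,\qquad\varphi
\]
give a square in $\cG_\Lambda$. Such squares are cofinal among all squares supported in $U_1\cap U_2$, $U_1$, $U_2$ and $U_1\cup U_2$. So it suffices to show that the total cofiber $T$ of the corresponding square of branes vanishes.

Choose a closed analytic hypersurface $P$ that separates the supports of $\alpha_1$ and $\alpha_2$ and whose conormal directions miss $\Lambda$. The image of $\Lambda|_P$ in $T^*P$ is subanalytic and isotropic. So for generic $c$ it does not contain $d(\varphi|_P)$ at any point of the level $c$. Let $\Lambda_P\subset T^*P$ be the image of the part of $\Lambda$ over a thin collar $P\times[-\epsilon,\epsilon]$. The four branes remain objects for the larger support
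\[
\Lambda\cup(\Lambda_P\times T^*[-\epsilon,\epsilon]),
\]
and it suffices to prove $T=0$ there. By Lemma~\ref{lem.carry}, $T$ is the cone of a map between two objects carried by one side of $P$. Reading the square in the other direction, it is also the cone of a map between two objects carried by the other side. Proposition~\ref{prop.barrier} gives $\hom(T,T)=0$.

For the microsupport, suppose $\varphi(q)=0$ and $d\varphi(q)\notin\Lambda$. Modify $\varphi$ away from $q$ so that $L_{\varphi>0}$ is an object. Let $b\geq0$ be a $C^1$-small bump function with $b(q)>0$. By Lemma~\ref{lem.morse}(1), restriction from $\{\varphi+b>0\}$ to $\{\varphi>0\}$ is an equivalence. As $b$ varies, the differences of these two sets form a neighborhood basis of $q$ in $\{\varphi\leq0\}$. So sections supported on $\{\varphi\le0\}$ have zero stalk at $q$, as required.

The microstalks are given by Lemma~\ref{lem.morse}(2). The last claim then follows from Corollary~\ref{cor.gen}.
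\end{proof}

Let $\Lambda\subset\Lambda'$ be subanalytic isotropic supports. By Theorem~\ref{thm.removal}, the right adjoint of stop removal embeds $\cC_\Lambda$ in $\cC_{\Lambda'}$ as the right orthogonal of the objects $D_x$ with $x\notin\Lambda$. By Proposition~\ref{prop.sheaf}, this says that
\begin{equation}\label{eqn.local}
\cC_\Lambda=\{G\in\cC_{\Lambda'} : \cF_G\text{ has microsupport in }-\Lambda\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm.cot}]
First suppose $\Lambda=T^*_\cS N$. Let $\mathcal K$ be the locally constant sheaf associated to $L_N$ in the category with empty stop.

\emph{Step 1. If $V$ is an open star, then $\cF_{\Theta V}$ has zero stalks off $V$, and the natural map $\cF_{\Theta V}\to\mathcal K$ is an equivalence on $V$.}

Choose a $C^1$ subanalytic function $\varphi\geq0$ on $Q$ with $V=\{\varphi>0\}$~\cite{DM}. By the existence of Thom stratifications for functions~\cite{Loi}, there is a finer triangulation $\cS'$ whose conormals contain every limit of the directions of $d\varphi$ at the frontier of $V$. The function $\varphi$ has finitely many critical values on the strata of $\cS'$. After rescaling $\varphi$ and smoothing it on $V$ in the strong $C^1$ topology, we find that $V$ is adapted to $T^*_{\cS'}N$. So is $N$.

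For this larger support the claim is Lemma~\ref{lem.stalk}. Part (2) gives the vanishing, part (3) compares $V$ with $N$, and part (1) removes the stop. In particular the resulting sheaf is $\cS$-constructible. By~\eqref{eqn.local}, the object $\Theta V$ already lies in $\cC_\Lambda$, so the claim holds for $\Lambda$.

\emph{Step 2. Morphisms between stars.} Let $U$ be the star of a stratum, and let $B$ be a small ball centered on that stratum. Every $\cF_G$ is constructible, so $L_B\to\Theta U$ is an equivalence by the Yoneda lemma. The objects $\Theta U$ with $U\in\cP$ are therefore compact. They generate $\cC_\Lambda$ by Proposition~\ref{prop.sheaf}.

By Step 1, $\hom(\Theta U,\Theta V)=0$ unless $U\subset V$. When $U\subset V$, Step 1 and Proposition~\ref{prop.local}, applied to both $N$ and $Q$, give equivalences
\begin{equation}\label{eqn.stars}
\hom_\Lambda(\Theta U,\Theta V)\simeq\hom_{T^*N}(L_B,L_N)\simeq\hom_{T^*Q}(L_B,L_Q).
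\end{equation}

\emph{Step 3. The module structure.} Let $\Gamma(A)=\hom_{T^*Q}(A,L_Q)$. This is an exact contravariant functor from $\lag_\Lambda(T^*N)$ to left $\cL$-modules. By Proposition~\ref{prop.local}, the compatible maps $\Theta U\to L_Q$ identify $\Gamma\circ\Theta$ on $\cP$ with the constant functor $\cL$. Let $\Gamma^\vee$ be the $\cL$-linear dual of $\Gamma$, which takes values in $\perf(\cL)$. Then~\eqref{eqn.stars} says that $\Gamma^\vee$ is an equivalence on $\hom(\Theta U,\Theta V)$ whenever $U\subset V$.

Let $\mathcal D\subset\cP\times D^\pi\lag_\Lambda(T^*N)$ be the full subcategory of pairs $(U,A)$ with $A$ in the thick subcategory generated by $\Theta U$. By the previous paragraph, $(U,A)\mapsto(U,\Gamma^\vee A)$ is an equivalence $\mathcal D\simeq\cP\times\perf(\cL)$. Its inverse gives a functor
\[
\cP\times\perf(\cL)\to\cC_\Lambda
\]
which is exact in the second variable and equals $\Theta$ on $\cP\times\{\cL\}$. Extend it by colimits to presheaves of $\cL$-modules on $\cP$, that is, to $\Sh_\Lambda(N;\cL)$. By Step 2, the extension is fully faithful on compact generators and takes them to compact generators. So it is an equivalence. Its inverse sends $G$ to a sheaf of $\cL$-modules whose underlying sheaf of spectra is $\cF_G$.

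\emph{Step 4. General supports.} Choose $\cS$ with $\Lambda\subset T^*_\cS N$. Microsupport depends only on the underlying sheaf of spectra. So by~\eqref{eqn.local}, the equivalence of Step 3 restricts to the desired one. The claim about $D_x$ is part of Proposition~\ref{prop.sheaf}.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

We use the uniqueness of subcritical Weinstein structures~\cite[Theorem~14.3]{CE} in the following form. Suppose two subcritical Weinstein structures on a manifold have the same Morse function, and their symplectic forms are joined by a path of non-degenerate two-forms. Then the structures are joined by a Weinstein homotopy whose path of forms is homotopic to the given path.

\begin{lemma}\label{lem.subcrit}
Let $M$ be a stably polarized Weinstein manifold. For large $k$ there are a compact manifold with boundary $\overline N$ and a Liouville isomorphism $M\times\CC^k\cong\hT N$ which respects stable polarizations up to homotopy.
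\end{lemma}

\begin{proof}
Write $TM\oplus\CC^k\cong\xi\otimes\CC$. For large $k$ we can split $\xi\cong TM\oplus\eta$ as real bundles. Let $\hat N$ be the total space of $\eta\to M$. Then $T\hat N$ is the pullback of $\xi$, and $T^*\hat N$ is the total space of $\eta\oplus\xi$. We have an isomorphism of real bundles
\[
TM\oplus\CC^k\cong\xi\oplus\xi\cong TM\oplus(\eta\oplus\xi).
\]
In the stable range, it is homotopic to the sum of the identity of $TM$ and an orthogonal trivialization of $\eta\oplus\xi$. This trivialization is a diffeomorphism $M\times\CC^k\to T^*\hat N$. Its derivative is homotopic to the symplectic bundle isomorphism given by the polarization.

Let $\phi$ be the Weinstein function of $M$. The function $\phi+|\cdot|^2$ on $\hat N$ induces a Weinstein structure on $T^*\hat N$~\cite[Example~11.12]{CE}. It is Liouville homotopic to $\hT N$, where $\overline N$ is a large sublevel set. Under our diffeomorphism, this structure and the product structure on $M\times\CC^k$ have the same Morse function. Both are subcritical. The quoted theorem and Moser's argument finish the proof.
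\end{proof}

On the Floer side we use the following results of Ganatra, Pardon and Shende.
\begin{itemize}
\item From~\cite{GPS2}: $\cW$ is invariant under Liouville isomorphisms and under passing from a sector to its stopped completion. Removing a tame stop is the quotient by its linking disks. For $M$ Weinstein, the K\"unneth functor from $\cW(M,\ff)$ to the category of $M\times\CC^k$ with support $\Lambda\times\RR^k$ is an equivalence on $D^\pi$, and it takes cocores and linking disks to linking disks.
\item From~\cite[Theorem~1.1 and the remark after it]{GPS3}: for a subanalytic isotropic stop, $D^\pi\cW(T^*N,\ff)$ is the category of compact objects of $\Sh_\Lambda(N;\ZZ)$. Linking disks and cotangent fibers corepresent microstalks and stalks.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Proposition~\ref{prop.convex}, we have $\lag_\Lambda(M)\simeq\lag_{\Lambda\times\RR^k}(M\times\hT B^k)$. Interpolate linearly between the Liouville form of $\hT B^k$ and the radial form of $\CC^k$. The two differ by the differential of a function that vanishes on $\RR^k$. So the Moser isotopy is generated by Hamiltonians vanishing on $M\times\RR^k$, and it preserves $\Lambda\times\RR^k$. By Proposition~\ref{prop.liouville} and Lemma~\ref{lem.subcrit},
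\[
\lag_\Lambda(M)\simeq\lag_{\Lambda\times\RR^k}(M\times\CC^k)\simeq\lag_{\fg}(\hT N),
\]
where $\fg$ is the image of the compact subanalytic isotropic set $\del_\infty(\Lambda\times\RR^k)$.

We now move $\fg$ by contact isotopies. By general position, we may assume it misses the Legendrian $\del_\infty\hat N$ at the end of the zero section. The two flows in the proof of Proposition~\ref{prop.convex} then carry it into $S^*N$. Realize $N$ as a domain with analytic boundary in its double $Q$.

Near $\fg$, our map from $\del_\infty(M\times\CC^k)$ to $S^*N$ is a smooth contact embedding between analytic contact manifolds. Approximate it by an analytic embedding. Then correct the approximation by Gray's theorem, applied to the linear path of analytic contact forms. The result is a nearby analytic contact embedding, so after one more isotopy $\fg\subset S^*N$ is subanalytic.

By Theorem~\ref{thm.removal} and Proposition~\ref{prop.convex}, the category $\lag_\fg(\hT N)$ is the quotient of
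\[
\lag_{\fg\sqcup\del_\infty\hat N}(\hT N)\simeq\lag_\fg(T^*N)
\]
by the linking disks of $\del_\infty\hat N$. By Lemma~\ref{lem.germ}, these are the cotangent fibers near $\del N$. For a ring spectrum $R$, let $\Sh^0(R)\subset\Sh_\fg(N;R)$ be the subcategory of sheaves that vanish near $\del N$. Theorem~\ref{thm.cot} gives
\[
\Ind\lag_\Lambda(M)\simeq\Sh^0(\cL).
\]
The same sequence of geometric steps, together with the results quoted from~\cite{GPS2,GPS3}, gives
\[
\Ind D^\pi\cW(M,\ff)\simeq\Sh^0(\ZZ).
\]

Let $\mathbb S$ be the sphere spectrum. The conditions defining $\Sh^0(R)$ depend only on the underlying sheaf of spectra, so $\Sh^0(R)$ is the category of $R$-modules in $\Sh^0(\mathbb S)$. The latter is compactly generated by corepresentatives of stalks. Let $\cA$ be its category of compact objects. Passing to compact objects above gives the two equivalences.

On either side, a cocore or linking disk $D$ becomes the linking disk at the same smooth point of $\fg$. Let $P_D\in\cA$ corepresent the microstalk there. Then $P_D\otimes R$ corepresents the same microstalk on $\Sh^0(R)$, which proves the last claim.
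\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor.main} and~\ref{cor.hom}]
Every Weinstein manifold can be deformed to an analytic one with subanalytic skeleton~\cite[Section~7]{GPS3}. The cobordism category is unchanged by Proposition~\ref{prop.liouville}, and so is $\cW$. Extension of scalars along $\cL\to\ZZ$ takes $\cA\otimes\perf(\cL)$ to $\cA\otimes\perf(\ZZ)$, which is~\eqref{eqn.conj}. For Corollary~\ref{cor.hom}, take $\mathbb F=\hom_\cA(P_D,P_{D'})$.
\end{proof}

\end{document}
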